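# The Sobolev stability threshold for non-monotone 2D shear flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the 2D Navier–Stokes equations on a torus near a shear flow with any number of nondegenerate critical points. We assume only that the linearized Euler operator has no unstable or embedded eigenvalues, and in a sufficiently short box we need no spectral assumption. We prove that Sobolev perturbations of size $\nu^{1/3}|\log\nu|^{-p}$ stay small, undergo inviscid damping, and relax to a shear flow on the time scale $\nu^{-1/3}$. This holds for all time if a force maintains the shear, and up to the diffusive time scale if it does not. The stability threshold of all these flows is therefore at most $1/3$, the exponent known for the Couette and Kolmogorov flows.

## 1. Introduction

How large can a disturbance of a linearly stable shear flow be, in terms of the Reynolds number, before linear theory stops describing it? Bedrossian, Vicol and Wang [BVW] gave a Sobolev bound for flows close to Couette. Here we treat general periodic profiles, which necessarily have critical points.

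Let $\Omega=(\mathbb R/L\mathbb Z)\times\mathbb T$, with $\mathbb T=\mathbb R/2\pi\mathbb Z$, and consider
$$\partial_t\tilde v+\tilde v\cdot\nabla\tilde v-\nu\Delta\tilde v+\nabla\tilde p=(\nu f(y),0),\qquad\nabla\cdot\tilde v=0.\tag{1.1}$$
A smooth profile $U_*(y)$ gives an exact solution $(U_b(t,y),0)$ in two ways.

- **(F)** The flow is forced: $f=-U_*''$ and $U_b=U_*$.
- **(U)** The flow is unforced: $f=0$ and $U_b=e^{\nu t\partial_{yy}}U_*$.

Write $\tilde v=(U_b,0)+v$, where $v$ has mean zero. Then $v=\nabla^\perp\psi=(-\partial_y\psi,\partial_x\psi)$, and $\omega=\Delta\psi$ solves
$$\partial_t\omega+U_b\partial_x\omega-U_b''\partial_x\psi+v\cdot\nabla\omega=\nu\Delta\omega,\qquad\omega(0)=\omega_{\rm in}.\tag{1.2}$$

### 1.1. Statement and discussion of the main result

We use the notion of embedded eigenvalue of Wei, Zhang and Zhao [WZZ1]. We call $U_*$ *spectrally stable* if the following holds for every positive $k\in\frac{2\pi}L\mathbb Z$ and every $c$ with $\operatorname{Im}c\ge0$. Let $Z_c=\{y:U_*(y)=c,\ U_*'(y)=0\}$. Then the only $\psi\in H^1(\mathbb T)$ that vanishes on $Z_c$ and solves
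$$\psi''-k^2\psi=\frac{U_*''\psi}{U_*-c-i0}\qquad\text{in }\mathcal D'(\mathbb T\setminus Z_c)\tag{1.3}$$
is $\psi=0$.

Below, $\omega_0$ is the average of $\omega$ in $x$, $\omega_{\neq}=\omega-\omega_0$, and $\Lambda=|\log\nu|$.

**Theorem 1.1.** *There are absolute constants $N$ and $p$ with the following property. Let $U_*\in C^\infty(\mathbb T)$ have only nondegenerate critical points and be spectrally stable. Then there are $\nu_0,\tau_*,c_0,C>0$, depending on $U_*$ and $L$, for which the following holds. Put $T_*=\infty$ in case (F) and $T_*=\tau_*/\nu$ in case (U). If $0<\nu\le\nu_0$ and*
$$\varepsilon:=\|\omega_{\rm in}\|_{H^N}\le\nu^{1/3}\Lambda^{-p},\tag{1.4}$$
*then for $0\le t<T_*$ the solution of (1.2) satisfies*
$$\|\omega_0(t)-e^{\nu t\partial_{yy}}\omega_{{\rm in},0}\|_{L^2}\le C\varepsilon\nu^{1/3}\Lambda^p,\tag{1.5}$$
$$\|\omega_{\neq}(t)\|_{L^2}\le C\varepsilon\min\{1,\Lambda^p\langle\nu^{1/3}t\rangle^{-2}\}\,e^{-c_0\nu^{1/2}t}.\tag{1.6}$$
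*The velocity satisfies the inviscid damping estimate*
$$\|v_{\neq}\|_{L^2(0,T_*;L^2)}+\Lambda^{-p}\|\langle t\rangle^{1/2}v_{\neq}\|_{L^2(0,T_*;L^2)}\le C\varepsilon.\tag{1.7}$$
*Moreover, there is $L_*(U_*)>0$ such that for $L\le L_*$ these conclusions hold without the assumption of spectral stability.*

For flows near Couette, [BVW] allows $\varepsilon\ll\nu^{1/2}$. Masmoudi and Zhao [MZ] reached $\nu^{1/3}$ for the Couette flow, and Wei and Zhang [WZ] lowered the regularity required. Li and Zhao [LZ1] obtained $\nu^{1/2}$ for general monotone flows.

For flows with critical points, the nonlinear results known to us concern special profiles.

- For the Poiseuille flow, the exponents $3/4+$, $2/3$ and $5/8$ were obtained in various geometries [CEW, LZZ, C]. See also [Z], and the account of symmetric flows in [C].
- For the Kolmogorov flow, Chen, Jia, Wei and Zhang [CJWZ] proved stability at size $\nu^{1/3}$, with no logarithmic loss.

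For general non-monotone profiles, the results known to us are linear [WZZ1, BCJ1, BCJ2]. The closest is that of Beekie, Chen and Jia [BCJ1], which gives estimates uniform in $\nu$ for periodic profiles with two critical points.

**Remark 1.2.** Theorem 1.1 requires no symmetry, convexity or closeness to a special flow. The number of critical points is arbitrary, and their critical values may coincide or be attained at regular points.

**Remark 1.3.** Estimate (1.6) gives $\|\omega_{\neq}\|_{L^2L^2}\lesssim\varepsilon\nu^{-1/6}\Lambda^p$. Up to the logarithm, this is the rate of enhanced dissipation found in [BVW] near Couette, although mixing now degenerates at the critical points.

**Remark 1.4.** In case (U), the nonzero modes have size $e^{-c_0\tau_*\nu^{-1/2}}$ at time $T_*$. Going further needs a hypothesis on the later profiles, since the heat flow can destroy nondegeneracy or spectral stability (compare [LZ2]).

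**Remark 1.5.** We do not prove that $1/3$ is optimal, and we do not optimize $N$ or $p$.

### 1.2. The linearized problem: inviscid damping, depletion and enhanced dissipation

At wave number $k\ne0$, the equation linearized at a profile $U$ is
$$\partial_tw+ik(Uw-U''\psi)=\nu(\partial_y^2-k^2)w.\tag{1.8}$$
Where $U'\ne0$, the vorticity oscillates like $e^{-iktU}$. The stream function then decays like $t^{-2}$, and viscosity acts at time $\nu^{-1/3}$. Near a critical point, viscosity acts only at time $\nu^{-1/2}$. However, the nonlocal term removes vorticity from that region. This is the depletion effect of Bouchet and Morita [BM].

Following [WZ] and [CJWZ], we subtract a linear solution $w_L$ and estimate the remainder in $L^2$. The critical interaction is the echo term $tU'v^y\partial_xw_L$, whose relative size is $\varepsilon\nu^{-1/3}$. The proof has three ingredients.

1. We prove a resolvent estimate uniform in $\nu$ and $k$. The argument by contradiction and blow-up goes back to [WZZ1].
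2. We prove a weighted version of it and commute with vector fields tangent to the critical layer. This gives the decay of $w_L$ without constructing Green's functions. Related vector fields, and the subtraction of the datum at a degenerate point, appear in [BCV].
3. We prove a smoothing estimate in the frames that oscillate with $w_L$, which controls the echo term. It uses a shifted form of the ghost multiplier of [BVW], and duality in the manner of Kato [K].

Section 2 treats the linear evolution and Section 3 the nonlinear problem. The resolvent bounds are proved in the appendices. Nothing from the works cited is used without proof.

### 1.3. Notation

The wave numbers $k,l$ lie in $\frac{2\pi}L\mathbb Z$, and $f_k(y)$ is a Fourier coefficient in $x$. We write $\|\cdot\|$ for the $L^2$ norm and $\langle t\rangle=(1+t^2)^{1/2}$. At wave number $k$ we put
$$\Delta=\partial_y^2-k^2,\qquad\|f\|_1^2=\|f'\|^2+k^2\|f\|^2,$$
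with $k$ replaced by $1$ in this norm when $k=0$. The dual norm is $\|\cdot\|_{-1}$, and the corresponding spaces are $\mathsf H^{\pm1}$. Thus $\|\Delta\psi\|_{-1}=\|\psi\|_1$ for $k\neq0$, and $\|f\|_\infty^2\lesssim\|f\|\|f\|_1$.

Constants in $\lesssim$ depend only on $U_*$ and $L$. The symbol $\lessapprox$ also allows an absolute power of $\Lambda$ and, in statements about one mode, of $\langle k\rangle$. We set
$$T_0=\nu^{-1/6},\qquad T_1=\nu^{-1/2}.$$

## 2. Estimates for the linearized problem

Fix a large absolute integer $n_0$, and let $\mathcal U=\{U:\|U-U_*\|_{C^{n_0}}\le\delta\}$ with $\delta$ small. The critical points of $U\in\mathcal U$ are denoted $y_j$. By conjugation it suffices to treat $k>0$. Put $\mu=\nu/k$ and $\gamma=\operatorname{Im}c\ge0$, and define
$$P\psi=(U-c)\Delta\psi-U''\psi+i\mu\Delta^2\psi.\tag{2.1}$$
If (1.8) has a source $F$, then $\hat\psi(c)=\int_0^\infty e^{ikct}\psi\,dt$ solves $P\hat\psi=(w(0)+\hat F)/(ik)$. The next two propositions are proved in Appendices A and B.

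**Proposition 2.1.** *Let $\eta>0$. For $\delta$ and $\nu_0$ small, $U\in\mathcal U$ and $\nu\le\nu_0$, the operator $P$ is invertible. If $P\psi=g_1+\mu^{1/2}g_2$, then*
$$\|\psi\|_1+\mu^{1/2}\|\Delta\psi\|_1\lesssim\|g_1\|_1+\|g_2\|_{-1},\tag{2.2}$$
*with a constant independent of $\eta$. Moreover,*
$$\|\psi\|_1+\mu^{1/2}\|\Delta\psi\|_1\lesssim\mu^{-1/4}\|P\psi\|,\qquad\|\psi\|\le\eta\mu^{-1/4}\|P\psi\|.\tag{2.3}$$
*For $k\ge k_*(U_*,\eta)$ this holds without spectral stability, with constants independent of $L$.*

Let $\partial_c$ denote differentiation in $\operatorname{Re}c$, and set $X=\partial_y+U'\partial_c$. In the time variable this is $X=\partial_y+iktU'$.

**Proposition 2.2.** *Fix $C_0$, and let $|c|\le C_0$ and $\gamma>0$. Suppose $P\hat\psi=g$, where $g$ is independent of $c$ and $\|g\|_{H^8}\le1$. Put $\hat w=\Delta\hat\psi$ and $\rho^2=\min_j|c-U(y_j)|+\mu^{1/2}$. Then*
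$$\|X\hat w\|\lessapprox\gamma^{-1/2},\qquad\|\partial_c^2\hat\psi\|+\|\partial_cX\hat\psi\|_{H^1}\lessapprox\rho^{-1}\gamma^{-1/2},\qquad\|\partial_cX\hat w\|\lessapprox\rho^{-1}\mu^{-1/2}.\tag{2.4}$$

### 2.1. Space-time estimates

Let $\bar U(t)\in\mathcal U$ satisfy $\|\partial_t\bar U\|_{C^2}\lesssim\nu$. Put $U=\bar U(0)$ and
$$\mathcal L(t)=\nu\Delta-\bar U\partial_x+\bar U''\partial_x\Delta^{-1}.$$
For functions of mean zero on a time interval $I=[t_0,t_1]$, define
$$\|z\|_{\mathcal N}^2=\sum_k\Big(\nu\|z_k\|_{L^2\mathsf H^1}^2+|k|\,\|z_k\|_{L^2\mathsf H^{-1}}^2\Big),\qquad\|z\|_Z=\|z\|_{L^\infty L^2}+\|z\|_{\mathcal N},$$
$$\|z\|_M^2=\sup_l\ \langle l\rangle^{-1}\sum_k|k-l|\,\|U'e^{iltU}z_k\|^2_{L^2(I\cap[0,T_1];\mathsf H^{-1})}.$$
Sources are measured by
$$\|F\|_*=\sup\Big\{\Big|\int_I\langle F,z\rangle\,dt\Big|:\ \|z\|_Z+\|z\|_M\le1\Big\}.$$
In particular $\|F\|_*\le\|F\|_{L^1L^2}$. The dual of $\mathcal N$ at wave number $k$ is $\mathcal N^*=|k|^{1/2}L^2\mathsf H^1+\nu^{1/2}L^2\mathsf H^{-1}$. By interpolation, for $k\ne0$,
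$$\|z_k\|_{L^2L^2}^2\le\min\{(\nu|k|)^{-1/2},(\nu k^2)^{-1}\}\,\|z_k\|_{\mathcal N}^2.\tag{2.5}$$

**Proposition 2.3.** *If $-\partial_tz=\mathcal L^*z+\varphi$ on $I$, then for every $k$*
$$\|z_k\|_Z\lesssim\|z_k(t_1)\|+\|\varphi_k\|_{\mathcal N^*}.\tag{2.6}$$
*If $\partial_th=\mathcal Lh+F$ on $I$, then*
$$\|h\|_Z\lesssim\|h(t_0)\|+\|F\|_*.\tag{2.7}$$

*Proof. Step 1: the direct problem with zero data.* Let $w=\Delta\psi$ solve $\partial_tw=\mathcal Lw+F$ at wave number $k$, with $w(t_0)=0$. We claim that $\|w\|_Z\lesssim\|F\|_{\mathcal N^*}$. For $k=0$ this is the energy estimate for the heat equation, so let $k>0$.

With frozen coefficients, $\mathcal L$ is sectorial, and by Proposition 2.1 its spectrum lies in the open left half-plane. We may therefore apply Plancherel's theorem in time to (2.2) and (2.3).

Put $T_k=(\nu k)^{-1/2}$. Take a partition of unity $\vartheta_n(t)$ with supports of length $2T_k$ and $|\vartheta_n'|\lesssim T_k^{-1}$. Freeze $\bar U$ on each support. Since $k\nu T_k=T_k^{-1}$, the function $\vartheta_nw$ solves the frozen equation with source $\vartheta_nF+F_n$, where $\|F_n\|\lesssim T_k^{-1}\|w\|$ on that support. Square summation gives
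$$\|w\|_{\mathcal N}\lesssim\|F\|_{\mathcal N^*}+T_k^{-1/2}\|w\|_{L^2L^2},\qquad k^{1/2}\|\psi\|_{L^2L^2}\lesssim\|F\|_{\mathcal N^*}+\eta T_k^{-1/2}\|w\|_{L^2L^2}.$$
Let $d=\nu^{1/2}\|w\|_{L^2\mathsf H^1}$. Since $T_k^{-1}\|w\|_{L^2L^2}^2\le d\|w\|_{\mathcal N}$, the first inequality gives $\|w\|_{\mathcal N}\lesssim\|F\|_{\mathcal N^*}+d$.

Integration by parts gives $|\operatorname{Im}\langle\bar U''\psi,w\rangle|\lesssim\|\psi\|\|\psi\|_1$. The energy identity and the second inequality then yield
$$\|w\|_{L^\infty L^2}^2+d^2\lesssim\big(k^{1/2}\|\psi\|_{L^2L^2}+\|F\|_{\mathcal N^*}\big)\|w\|_{\mathcal N}\lesssim\|F\|_{\mathcal N^*}\|w\|_{\mathcal N}+\eta\|w\|_{\mathcal N}^2.$$
Fixing $\eta$ small proves the claim. When $L\le2\pi/k_*$, neither this choice nor Proposition 2.1 uses spectral stability.

*Step 2: the adjoint problem.* Duality with Step 1 bounds $\|z_k\|_{\mathcal N}$ as in (2.6). The adjoint equation can be written
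$$\partial_tz_k+ik\bar Uz_k=-\nu\Delta z_k+ik\Delta^{-1}(\bar U''z_k)-\varphi_k.\tag{2.8}$$
Its right side has $\mathcal N^*$ norm $\lesssim\|z_k\|_{\mathcal N}+\|\varphi_k\|_{\mathcal N^*}$. Pairing with $z_k$ bounds $\|z_k\|_{L^\infty L^2}$, which proves (2.6).

*Step 3: the oscillating frames.* Let $b_k$ be the right side of (2.6). We claim that on $I\cap[0,T_1]$
$$|k-l|\,\|U'e^{iltU}z_k\|_{L^2\mathsf H^{-1}}^2\lesssim b_k^2.\tag{2.9}$$
Take a smooth partition of unity of $\{U'\ne0\}$, with boundedly many cutoffs $\chi$ for each dyadic $\lambda\le1$. Each $\chi$ is supported well inside an interval of length $\lesssim\lambda$ on which $|U'|\approx\lambda$, and satisfies $|\chi'|\lesssim\lambda^{-1}$. On that interval $\xi=U/\lambda$ is a coordinate, with $|\xi'|\approx1$ and $|\xi''|\lesssim\lambda^{-1}$.

Let $\zeta$ be the Fourier variable of $\xi$, and put $\kappa=|k|+\lambda^{-1}$. Let $H_\kappa^{\pm1}$ be the spaces with Fourier weights $(\kappa^2+\zeta^2)^{\pm1/2}$. Sobolev embedding gives the first of the following bounds, and duality gives the second:
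$$\|\chi f\|_{H^1_\kappa}\lesssim\lambda^{-1/2}\|f\|_1,\qquad\|\chi f\|_{H^{-1}_\kappa}\lesssim\|f\|_{-1}.\tag{2.10}$$

Put $u=\chi z_k$, and let $B$ be the multiplier $\arctan((\zeta+l\lambda t)/\kappa)$. We differentiate $\langle Bu,u\rangle$ in time. The transport term $ikUu=ik\lambda\xi u$, together with $\partial_tB$, produces the symbol
$$(\partial_t-k\lambda\partial_\zeta)B=\frac{(l-k)\lambda\kappa}{\kappa^2+(\zeta+l\lambda t)^2},\qquad\lambda\kappa\ge1.$$
By (2.10), the right side of (2.8) contributes $O(\lambda^{-1/2}b_k^2)$ after integration in time.

The remaining term comes from $V=\bar U-U$, for which $\|V\|_{C^2}\lesssim\nu T_1=\nu^{1/2}$. Extend $V$ from $\operatorname{supp}\chi$ to $\mathbb R_\xi$ by cutting off its difference from a constant at scale $\lambda$. Then $\|\widehat{\partial_\xi V}\|_{L^1}\lesssim\nu^{1/2}$. Since $|\partial_\zeta B|\le\kappa^{-1}$, we get $\|k[B,V]\|_{L^2\to L^2}\lesssim\nu^{1/2}$. This term is absent if $k=0$, and otherwise contributes $O(b_k^2)$ by (2.5). Hence
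$$|k-l|\int\|e^{iltU}u\|_{H^{-1}_\kappa}^2\,dt\lesssim\lambda^{-1/2}b_k^2.$$
Because $|U'|\,dy=\lambda\,|d\xi|$, the first bound in (2.10), applied to a larger cutoff, gives
$$\|U'e^{iltU}\chi z_k\|_{-1}\lesssim\lambda^{1/2}\|e^{iltU}u\|_{H^{-1}_\kappa}.$$
The series $\sum\lambda^{1/4}$ converges, so (2.9) follows.

*Step 4: duality.* For $t\in I$, let $z$ solve the adjoint problem on $[t_0,t]$ and vanish afterwards. Then
$$\langle h(t),z(t)\rangle+\int\langle h,\varphi\rangle=\langle h(t_0),z(t_0)\rangle+\int\langle F,z\rangle.$$
By Steps 2 and 3, $\|z\|_Z+\|z\|_M\lesssim\|z(t)\|+\|\varphi\|_{\mathcal N^*}$. Taking the supremum over $z(t)$ and $\varphi$ proves (2.7). ∎

### 2.2. Decay of smooth solutions

**Proposition 2.4.** *Let $w=\Delta\psi$ solve (1.8), with $U\in\mathcal U$ and $\|w(0)\|_{H^8}\le1$. Put $A(t)=\langle t\rangle^2\|\psi\|+\langle t\rangle\|X\psi\|_{H^1}$. Then on $[0,T_1]$*
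$$\int_0^{T_1}\frac{A^2}{\langle t\rangle}\,dt\lessapprox1,\qquad\|\psi\|_\infty\lessapprox\frac A{\langle t\rangle^{3/2}},\qquad\|\psi'\|_\infty\lessapprox\frac A{\langle t\rangle},\tag{2.11}$$
$$\|w\|\lessapprox\langle\nu^{1/3}t\rangle^{-2},\qquad\|Xw\|\lessapprox\langle\nu^{1/3}t\rangle^{-1}.\tag{2.12}$$

*Proof.* Let $1\le T\le T_1$ and $\gamma=1/(kT)$. For $|c|\ge C_0$ large, a Neumann series around $i\mu\Delta-c$ gives $\|\partial_c^j\hat w\|_{H^1}\lessapprox|c|^{-1-j}$ for $j\le2$. On the rest of the line we use (2.4) and $\int\rho^{-2}\,d\operatorname{Re}c\lessapprox1$. Plancherel's theorem, and standard energy estimates for $t\le1$, give
$$\int_0^T(A^2+\|Xw\|^2)\,dt\lessapprox T,\qquad\int_0^{T_1}t^2\|Xw\|^2\,dt\lessapprox\nu^{-1}.\tag{2.13}$$
Dyadic summation proves the first bound in (2.11). Splitting the integrals at $t=\nu^{-1/3}$, we also get
$$\int_0^{T_1}\|Xw\|^2\,dt\lessapprox\nu^{-1/3},\qquad\int_0^{T_1}t\|Xw\|^2\,dt\lessapprox\nu^{-2/3}.\tag{2.14}$$

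Since $X=e^{-iktU}\partial_ye^{iktU}$, we have $\|f\|_\infty^2\lesssim\|f\|(\|f\|+\|Xf\|)$. Also
$$\psi'=X\psi-iktU'\psi,\qquad X\psi'=(X\psi)'-iktU''\psi,$$
so $\|\psi'\|+\|X\psi'\|\lessapprox A/\langle t\rangle$. This proves the rest of (2.11).

Proposition 2.3, with $\bar U$ constant in time, gives $\|w\|_{L^\infty L^2}+\nu^{1/2}\|w\|_{L^2\mathsf H^1}\lesssim1$. Set
$$S^2=\sup_tt^4\|w\|^2+\nu\int t^4\|w\|_1^2\,dt.$$
The energy identity has right side $O(k\|\psi\|\|\psi'\|)\lessapprox A^2\langle t\rangle^{-3}$. Multiplying it by $t^4$ gives $S^2\lessapprox\int t^3\|w\|^2dt+\nu^{-1}$.

We have $U'^2+U''^2\gtrsim1$ and $(|w|^2)'=2\operatorname{Re}(\bar wXw)$. Integrating by parts in $\int(U')'U''|w|^2$ therefore shows that
$$\|w\|^2\lesssim\|U'w\|\|Xw\|+\|U'w\|^2.$$
Also $t\|U'w\|\lesssim\|w\|_1+\|Xw\|$. By (2.13), (2.14) and Hölder's inequality,
$$\int t^3\|w\|^2dt\lesssim\int\Big(t^2\|w\|_1\|Xw\|+t\|w\|_1^2+(t+t^2)\|Xw\|^2\Big)dt\lessapprox\nu^{-2/3}S+\nu^{-1}S^{1/2}+\nu^{-1}.$$
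Thus $S\lessapprox\nu^{-2/3}$, which gives the first bound in (2.12).

Finally, $X$ commutes with $\partial_t+ikU$, and $[\Delta,X]=2iktU''\partial_y+iktU'''$. Hence $\|Xw\|_{H^{-1}}$ and $\|X(U''\psi)\|_{H^1}$ are both $\lessapprox A/\langle t\rangle$. Applying $X$ to (1.8), we obtain
$$\frac d{dt}\|Xw\|^2\lessapprox A^2\langle t\rangle^{-2}+\nu t\|w\|_1\|Xw\|.$$
By (2.13), the right side has integral $\lessapprox1$. With the weight $t^2$ we get
$$\sup_tt^2\|Xw\|^2\lessapprox\int t\|Xw\|^2dt+\int A^2dt+\nu^{1/2}S\,\|tXw\|_{L^2L^2}\lessapprox\nu^{-2/3}.$$
This proves the second bound in (2.12). ∎

## 3. The nonlinear problem

We now prove Theorem 1.1. Absorb the initial zero mode into the background by setting
$$\bar U=U_b+e^{\nu t\partial_{yy}}v^x_{{\rm in},0},\qquad w=\omega-e^{\nu t\partial_{yy}}\omega_{{\rm in},0}.$$
If $N$ is large and $\nu_0,\tau_*$ are small, then $\bar U(t)\in\mathcal U$ for $t<T_*$, and $\|\partial_t\bar U\|_{C^2}\lesssim\nu$. Write $v_h=\nabla^\perp\psi_h$, with $\Delta\psi_h=h$. Then
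$$\partial_tw=\mathcal L(t)w-v_w\cdot\nabla w,\qquad w(0)=\omega_{{\rm in},\neq}.\tag{3.1}$$
The solution is global and smooth for $t>0$. The norms below are therefore continuous in the right endpoint of the time interval.

### 3.1. The equation for the remainder

Let $U=\bar U(0)$ and $V=\bar U-U$. Let $w_L$ solve $\partial_tw_L=\mathcal L(0)w_L$ with $w_L(0)=w(0)$, and let $v_L=\nabla^\perp\psi_L$ be its velocity. The remainder $h=w-w_L$ satisfies $h(0)=0$ and
$$\partial_th-\mathcal L(t)h+v_L\cdot\nabla h=R-v_h\cdot\nabla w_L-v_h\cdot\nabla h,\tag{3.2}$$
where
$$R=-v_L\cdot\nabla w_L-V\partial_xw_L+V''\partial_x\psi_L.$$

Put $f_l=e^{iltU}w_{L,l}$ and $X=\partial_y+tU'\partial_x$. For $N$ large we may sum Proposition 2.4 over the modes. On $[0,T_1]$ this gives
$$\|v_L\|_{L^1L^\infty}+\|\partial_xv_L\|_{L^1L^\infty}+\|X\psi_L\|_{L^1L^\infty}+T_0\|v_L^y\|_{L^2(T_0,T_1;L^\infty)}\lessapprox\varepsilon,\tag{3.3}$$
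$$\sum_l\langle l\rangle^3\sup_t\Big(\langle\nu^{1/3}t\rangle\|f_l\|_{H^1}+\langle\nu^{1/3}t\rangle^2\|f_l\|\Big)\lessapprox\varepsilon.\tag{3.4}$$
We have $v_L\cdot\nabla w_L=\partial_x\psi_L\,Xw_L-X\psi_L\,\partial_xw_L$ and $\|V\|_{C^2}\lesssim\nu t$. Hence
$$\|R\|_{L^1L^2}\lessapprox\varepsilon^2+\varepsilon\int_0^{T_1}\nu t\langle\nu^{1/3}t\rangle^{-2}dt\lessapprox\varepsilon\nu^{1/3}.\tag{3.5}$$

Let $q$ be an absolute constant that dominates the powers of $\Lambda$ in these bounds and in the finitely many bounds derived from them below. Take $p=q+1$ and set
$$\theta=\Lambda^q\varepsilon\nu^{-1/3}\le\Lambda^{-1},\qquad\sigma=\Lambda^q\varepsilon\nu^{1/3}=\theta\nu^{2/3}.$$

**Lemma 3.1.** *For functions $h,\tilde h$ of mean zero, on any time interval,*
$$\|v_{h,\neq}\cdot\nabla\tilde h\|_*\lesssim\nu^{-2/3}\|h\|_{\mathcal N}\|\tilde h\|_{L^\infty L^2},\qquad\|v_{h,0}\cdot\nabla\tilde h\|_*\lesssim\nu^{-2/3}\|h\|_{L^\infty L^2}\|\tilde h\|_{\mathcal N}.\tag{3.6}$$
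*On subintervals of $[0,T_1]$,*
$$\|v_h\cdot\nabla w_L\|_*\lesssim\theta\|h\|_Z.\tag{3.7}$$

*Proof.* By (2.5) and $\|v_{h,k}\|_\infty^2\lesssim\|v_{h,k}\|\|h_k\|$,
$$\|v_{h,k}\|_{L^2L^\infty}^2\lesssim\min\{\nu^{-1/4}|k|^{-3/4},\ \nu^{-1/2}|k|^{-3/2}\}\,\|h_k\|_{\mathcal N}^2.$$
The sum of these coefficients is $O(\nu^{-1/3})$, so $\|v_{h,\neq}\|_{L^2L^\infty}\lesssim\nu^{-1/6}\|h\|_{\mathcal N}$. Moving the divergence onto the test function proves the first bound in (3.6).

The second bound follows from $\|v_{h,0}\|_\infty\lesssim\|h\|$ and from the consequence $\||\partial_x|^{1/2}z\|_{L^2L^2}\lesssim\nu^{-1/3}\|z\|_{\mathcal N}$ of (2.5). We apply the latter to both $\tilde h$ and the test function.

For (3.7), write
$$v_h\cdot\nabla w_L=v_h^x\partial_xw_L+v_h^yXw_L-tU'\partial_x\psi_h\,\partial_xw_L.$$
Since $\|v_h\|_{L^2_xL^\infty_y}\lesssim\|h\|$, (3.4) bounds the first two terms in $L^1L^2$ by $C\theta\|h\|_{L^\infty L^2}$.

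The last term is the echo term. Its pairing with a test function $z$ is bounded by a constant times
$$\sum_l\sum_{k\ne l}|l|\,|k-l|\int\big|\langle tf_l\,\psi_{h,k-l},\ U'e^{iltU}z_k\rangle\big|\,dt.$$
The $\mathsf H^1$ norm of $f_l\psi_{h,k-l}$ at wave number $k$ is $\lesssim\langle l\rangle\|f_l\|_{H^1}\|h_{k-l}\|_{-1}$. Cauchy–Schwarz in $t$ and $k$, followed by (3.4), bounds the sum by
$$C\sum_l\langle l\rangle^3\|tf_l\|_{L^\infty H^1}\,\|h\|_{\mathcal N}\|z\|_M\lesssim\theta\|h\|_{\mathcal N}\|z\|_M.\qquad∎$$

**Proposition 3.2.** *If $\nu_0$ is small, then on $[0,T_1]$*
$$\|h\|_{L^\infty L^2}+\|v_{h,\neq}\|_{L^2L^2}\lesssim\sigma.\tag{3.8}$$

We prove this in two stages, because $v_L\cdot\nabla h$ cannot be treated as a small source at early times.

### 3.2. The interval $[0,T_0]$

On $[0,T]$, with $T\le T_0$, set
$$E=\|h\|_{L^\infty L^2}+\nu^{1/2}\|\nabla h\|_{L^2L^2},\qquad D=\|v_{h,\neq}\|_{L^2L^2}.$$
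By (3.4), $\|\nabla w_L\|_{L^\infty_xL^2_y}\lessapprox\varepsilon\langle t\rangle$. Since $T_0^2=\nu^{-1/3}$, it follows that $\|v_h\cdot\nabla w_L\|_{L^1L^2}\lesssim\theta E$.

In the energy identity for (3.2), the transport terms vanish. Also $\langle\bar U''\partial_x\psi_h,h\rangle=-\int\bar U'''\partial_x\psi_h\partial_y\psi_h$, and only nonzero modes contribute to this integral. Therefore
$$E^2\lesssim D^2+\sigma E+\theta E^2.\tag{3.9}$$

We estimate $D$ by duality. Let $\varphi=\varphi_{\neq}$ satisfy $\|\nabla\varphi\|_{L^2L^2}\le1$, and let $z$ solve the adjoint problem with source $\varphi$ and $z(T)=0$. By (2.6),
$$\|z\|_{L^\infty L^2}\lesssim1,\qquad|k|\,\|z_k\|_{L^2\mathsf H^{-1}}\lesssim\|\varphi_k\|_{L^2\mathsf H^1}.$$
Thus (2.8) is a backward advection–diffusion equation whose source is bounded in $L^2\mathsf H^1$ by $C\|\varphi_k\|_{L^2\mathsf H^1}$. Its propagator over a time $s$ has norm $O(\langle s\rangle)$ on $\mathsf H^1$, as one sees by differentiating once in $y$. Consequently
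$$\|\nabla z\|_{L^\infty L^2}\lesssim T_0^{3/2}=\nu^{-1/4}.$$
Pair (3.2) with $z$, integrate the transport terms by parts, and take the supremum over $\varphi$. This gives
$$D\lesssim\sigma+\theta E+\nu^{-1/4}\|(v_L+v_h)h\|_{L^1L^2}.$$
By (3.3), $\|v_Lh\|_{L^1L^2}\lesssim\theta\nu^{1/3}E$. Also
$$\|v_hh\|\le\|v_h\|_{L^4}\|h\|_{L^4}\lesssim\|h\|^{3/2}\|\nabla h\|^{1/2},$$
whose time integral is $\lesssim T_0^{3/4}\nu^{-1/4}E^2=\nu^{-3/8}E^2$.

Combining these bounds with (3.9), we obtain $E+D\lesssim\sigma+\nu^{-5/8}E^2$. Since $\nu^{-5/8}\sigma\le\theta$, continuity gives $E+D\lesssim\sigma$ on $[0,T_0]$.

### 3.3. The interval $[T_0,T_1]$

All norms are now taken on $[T_0,T]$, with $T\le T_1$. By (3.3),
$$\|v_L^y\partial_yh\|_{L^1L^2}\lessapprox\varepsilon T_0^{-1}\nu^{-1/2}\|h\|_Z=\varepsilon\nu^{-1/3}\|h\|_Z.$$
By (3.5) and Lemma 3.1, equation (3.2) therefore takes the form
$$\partial_th-\mathcal Lh+v_L^x\partial_xh=F,\qquad\|F\|_*\lesssim\sigma+\theta\|h\|_Z+\nu^{-2/3}\|h\|_Z^2.\tag{3.10}$$
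Split $h=h_<+h_>$ at $|k|=\nu^{-1/3}$. Put $b(t)=\nu^{-1/3}\|v_L\|_\infty+\|\partial_xv_L\|_\infty$, so that $\int b\,dt\lesssim\theta$.

For the low modes, $v_L^x\partial_xh=\partial_x(v_L^xh)-h\,\partial_xv_L^x$ gives $\|(v_L^x\partial_xh)_<\|\le b\|h\|$. By (2.7),
$$\|h_<\|_Z\lesssim\sigma+\|F\|_*+\theta\|h\|_Z.$$

For the high modes we use the energy identity. When $|k|>\nu^{-1/3}$, we have $|k|^{-1/2}\|h_k\|\le\nu^{1/2}\|h_k\|_1$. Hence
$$\|h_>\|_Z+\|h_>\|_M\lesssim E_>:=\|h_>\|_{L^\infty L^2}+\nu^{1/2}\|\nabla h_>\|_{L^2L^2}.$$
The nonlocal term contributes $O(\|v_{h_>}\|^2)=O(\nu^{4/3}\|\nabla h_>\|^2)$, which the dissipation absorbs. For the transport term,
$$|\langle v_L^x\partial_xh,h_>\rangle|\le|\langle v_L^x\partial_xh_<,h_>\rangle|+\tfrac12|\langle h_>\partial_xv_L^x,h_>\rangle|\lesssim b\|h\|^2.$$
Thus $E_>^2\lesssim\sigma^2+\|F\|_*E_>+\theta\|h\|_Z^2$.

Combining the two frequency ranges with (3.10) gives
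$$\|h\|_Z\lesssim\sigma+\theta^{1/2}\|h\|_Z+\nu^{-2/3}\|h\|_Z^2.$$
Since $\nu^{-2/3}\sigma=\theta$ is small, continuity yields $\|h\|_Z\lesssim\sigma$. This proves Proposition 3.2. ∎

### 3.4. Later times and conclusion

By (3.4) and (3.8), $\|w(T_1)\|\lesssim\sigma$. Let $\beta=c_1\nu^{1/2}$ and $W=e^{\beta(t-T_1)}w_{\neq}$. From (3.1),
$$\partial_tW-\mathcal LW=\beta W-(v_W\cdot\nabla w)_{\neq}-v_{w,0}\cdot\nabla W,\qquad\partial_tw_0-\nu w_0''=-(v_{w,\neq}\cdot\nabla w_{\neq})_0.$$
By (2.5), $\|\beta W\|_*\lesssim c_1\|W\|_{\mathcal N}$. On $[T_1,T]$, with $T<T_*$, estimates (2.7) and (3.6) give
$$\|W\|_Z\lesssim\sigma+\big(c_1+\nu^{-2/3}\|w\|_{L^\infty L^2}\big)\|W\|_Z,\qquad\|w_0\|_{L^\infty L^2}\lesssim\sigma+\nu^{-2/3}\|W\|_Z^2.$$
Fix $c_1$ small. By continuity,
$$\|W\|_Z+\|w_0\|_{L^\infty L^2}\lesssim\sigma\qquad\text{on }[T_1,T_*).\tag{3.11}$$

Estimate (1.5) follows from (3.8) and (3.11).

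For $t\le T_1$, estimate (1.6) follows from (3.4), (3.8) and $\|w_L\|_Z\lesssim\varepsilon$, because $\nu^{1/3}\lesssim\langle\nu^{1/3}t\rangle^{-2}$ there. For $t\ge T_1$ it follows from (3.11), with $c_0=c_1/2$.

Finally, $\|v_L\|_{L^2L^2}\lesssim\varepsilon$, and (2.11) gives $\|\langle t\rangle^{1/2}v_L\|_{L^2(0,T_1;L^2)}\lessapprox\varepsilon$. The contributions of $h$ and $W$ to (1.7) are $O(T_1^{1/2}\sigma)=O(\varepsilon)$.

Spectral stability entered only through Proposition 2.1, so it is not needed when $L\le2\pi/k_*$. This proves Theorem 1.1. ∎

## Appendix A. The resolvent estimate

Let $P\psi=g_1+\mu^{1/2}g_2$, and put $w=\Delta\psi$ and $G=U''\psi+g_1$. Then
$$(U-c)w+i\mu\Delta w=G+\mu^{1/2}g_2.\tag{A.1}$$
We use the notation
$$|g|=\|g_1\|_1+\|g_2\|_{-1},\qquad d=\gamma\|w\|^2+\mu\|w\|_1^2,$$
$$r=(U'^4+|U-c|^2+\mu)^{1/4},\qquad\rho_j=r(y_j).$$
For bounded $c$ we have $|r'|\lesssim1$. Moreover $r\approx\rho_j+|y-y_j|$ near $y_j$, and $r\approx1$ away from the critical points.

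**Lemma A.1.** *We have*
$$d\lesssim(\|\psi\|+|g|)\|\psi\|_1+|g|^2,\qquad\mu^{1/2}\|w\|^2\le d^{1/2}\|\psi\|_1.\tag{A.2}$$
*For bounded $c$,*
$$\sum_j\rho_j^{-1/2}|G(y_j)|+\|G/r\|+\|(U-c)w/r\|\lesssim\|\psi\|_1+|g|.\tag{A.3}$$

*Proof.* Pairing (A.1) with $w$ and taking imaginary parts gives the first bound in (A.2). The second is $\|w\|^2\le\|w\|_1\|w\|_{-1}$.

For (A.3), normalize $\|\psi\|_1+|g|=1$. If $k\rho_j\ge1$, then $|G(y_j)|\lesssim k^{-1/2}\le\rho_j^{1/2}$. Otherwise, test (A.1) against a bump $\varphi$ of unit mass and width $\approx\rho_j$ at $y_j$. We have
$$\|(U-c)\varphi\|_1+\mu^{1/2}\|\varphi\|_1\lesssim\rho_j^{1/2},\qquad\int G\varphi=G(y_j)+O(\rho_j^{1/2}).$$
This bounds $G(y_j)$, and Hardy's inequality then bounds $G/r$.

Finally, pair (A.1) with $(U-c)r^{-2}w$. The viscous term and the term $g_2$ are controlled by
$$\mu^{1/2}\|(U-c)r^{-2}w\|_1\lesssim\mu^{1/2}\|w\|_1+\mu^{1/4}\|w\|\lesssim1.\qquad∎$$

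The next lemma describes a regular critical layer.

**Lemma A.2.** *Let $J$ be a bounded open interval, and let $V_n\to V$ in $C^3(\bar J)$ with $V'\ne0$ on $\bar J$. Let $c_n\to c$, $\operatorname{Im}c_n\ge0$ and $\mu_n\to0^+$. Suppose that*
$$(V_n-c_n)W_n+i\mu_n(W_n''-\kappa_n^2W_n)=G_n+\mu_n^{1/2}(a_n'+\kappa_nb_n).$$
*Assume that $G_n\rightharpoonup G$ in $H^1(J)$, that $a_n,b_n,\mu_n^{1/2}W_n\to0$ in $L^2(J)$, and that*
$$d_n=(\operatorname{Im}c_n+\mu_n\kappa_n^2)\|W_n\|^2+\mu_n\|W_n'\|^2$$
*is bounded. Then:*

*(i) $\langle\varphi_n,W_n\rangle\to0$ whenever $\varphi_n\rightharpoonup0$ in $H^1$ with supports in a fixed compact subset of $J$.*

*(ii) If $\kappa_n$ is bounded, then $W_n\to G/(V-c-i0)$ in distributions.*

*(iii) If also $d_n\to0$, then this limit belongs to $L^2_{\rm loc}$.*

*Proof.* Let $0\le\chi\le1$ be a cutoff in $J$. Regard $u_n=\chi W_n$ as a function of $\xi=V_n(y)$, with Fourier variable $\zeta$. The leading viscous term is $i\mu_n\partial_\xi(m\,\partial_\xi u_n)$, where $m=V_n'^2$. Let $m_0$ be a value of $m$ on $\operatorname{supp}\chi$. Taking the Fourier transform gives
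$$\tfrac12\partial_\zeta|\hat u_n|^2=(\operatorname{Im}c_n+\mu_n\kappa_n^2+\mu_nm_0\zeta^2)|\hat u_n|^2+O(|\widehat{\chi G_n}||\hat u_n|)+e_n,\tag{A.4}$$
where
$$\limsup\|e_n\|_{L^1}\lesssim\Big(\operatorname*{osc}_{\operatorname{supp}\chi}V'^2\Big)\limsup d_n.$$
Indeed, the term with $m-m_0$ gives this bound by Plancherel's theorem. All other errors have the form $\mu_n^{1/2}(\partial_\xi\tilde a_n+(1+\kappa_n)\tilde b_n)$, with $\tilde a_n,\tilde b_n\to0$ in $L^2$, and contribute $o(1)$.

The functions $\widehat{\chi G_n}$ are bounded in $L^1$. Integrating (A.4) from $\zeta$ to $+\infty$ shows that $\hat u_n$ is bounded in $L^\infty$. This proves (i), because a compactly supported sequence that is weakly null in $H^1$ has Fourier transforms tending to zero in $L^1$.

In (ii), every subsequential limit solves $(V-c)W=G$. If $c\notin V(J)$, both (ii) and (iii) follow. Otherwise $W=G/(V-c-i0)+\alpha\delta_{y_*}$, where $V(y_*)=c$. Take $\chi=1$ near $y_*$. The localized Fourier transform of the first term tends to zero as $\zeta\to+\infty$. The same integration of (A.4) therefore gives $|\alpha|^2\lesssim\operatorname{osc}V'^2$. Shrinking the support of $\chi$ yields $\alpha=0$.

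If $d_n\to0$, we may also integrate (A.4) from $-\infty$. The limiting Fourier transform then tends to zero at $-\infty$ as well, which means that $G(y_*)=0$. Hardy's inequality proves (iii). ∎

*Proof of Proposition 2.1.* For $|c|\ge C_0$ large, a Neumann series in $\mathsf H^{-1}$ gives $\|\psi\|_1\lesssim\|P\psi\|_{-1}$, and the assertions follow from (A.2).

For $|c|\le C_0$ we argue by contradiction. Consider sequences with $U_n\to U_*$, $\nu_n\to0$ and $c_n\to c_\infty$. We may assume that $k_n$ is constant or tends to infinity. We usually omit the index $n$.

*Step 1: the weak limit vanishes.* Suppose that $\|\psi\|_1+\|g_1\|_1$ is bounded and that $\|g_1\|+\|g_2\|_{-1}\to0$. We claim that $\|\psi\|\to0$.

This is clear if $k\to\infty$. Otherwise, let $\psi_\infty$ be a weak $H^1$ limit. By (A.2) and Lemma A.2(ii), it solves (1.3) near every regular point. Near a critical point where $U_*\ne c_\infty$, we pass to the limit in (A.1) directly. At the other critical points $\rho_j\to0$, so $\psi_\infty$ vanishes there by (A.3). Spectral stability now gives $\psi_\infty=0$.

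*Step 2: there is no concentration.* If (2.2) fails, (A.2) allows us to assume that $\|\psi\|_1=1$ and $|g|\to0$. By Step 1 and (A.2),
$$\|\psi\|+\|G\|+d+\mu^{1/2}\|w\|^2\to0.\tag{A.5}$$
Let $e=|\psi'|^2+k^2|\psi|^2$. We show that the integral of $e$ near every point tends to zero, which contradicts $\int e=1$.

For a fixed cutoff $\chi$,
$$\int\chi^2e=-\langle\chi^2\psi,w\rangle+o(1).$$
Near a regular point this tends to zero by Lemma A.2(i). Near a critical point where $U_*\ne c_\infty$, it tends to zero because $\chi w$ is bounded in $L^2$ by (A.3).

It remains to treat a critical point $y_j$ with $U(y_j)-c\to0$. Near it put $\Psi=G/U''=\psi+g_1/U''$. Let $\chi$ be any cutoff supported in a fixed small neighborhood of $y_j$, with $|\chi'|\lesssim1/r$. Integration by parts gives
$$\int\chi^2e=-\operatorname{Re}\langle\chi^2\Psi,w\rangle+O(\|\chi'G\|)+o(1).\tag{A.6}$$
Pair (A.1) with $\chi^2w/U''$ and take real parts. The viscous contribution is $O(\mu^{3/4}\|w\|_1\|w\|)=o(1)$. Together with (A.6), this gives
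$$\int\chi^2\frac{U-\operatorname{Re}c}{U''}|w|^2+\int\chi^2e\lesssim\|\chi'G\|+o(1).\tag{A.7}$$

Put $\varkappa=2(\operatorname{Re}c-U(y_j))/U''(y_j)$. If $\varkappa\le C(\gamma+\mu^{1/2})$ along a subsequence, the first integral in (A.7) is at least $-o(1)$ by (A.5). A fixed cutoff then gives $\int\chi^2e\to0$.

Otherwise $\varkappa=\lambda^2$, with $\lambda\to0$ and $(\gamma+\mu^{1/2})/\lambda^2\to0$. Rescale by
$$y=y_j+\lambda s,\qquad\Psi_n=\lambda^{-1/2}\Psi,\qquad W_n=\lambda^{3/2}w,\qquad\kappa_n=k\lambda.$$
The rescaled viscosity $\mu/\lambda^4$ tends to zero, and $d$ is unchanged. By (A.3), on expanding intervals,
$$\|\Psi_n'\|+\kappa_n\|\Psi_n\|+\|\Psi_n/\langle s\rangle\|\lesssim1,$$
and $W_n$ is bounded in $L^2$ near $s=0$. Lemma A.2 applies on bounded intervals away from $s=0$.

We claim that $\Psi_n\to0$ in $L^2_{\rm loc}$. This is clear if $\kappa_n\to\infty$. If $\kappa_n\to\kappa<\infty$, Lemma A.2(iii) shows that any weak limit $\Phi$ lies in $H^2_{\rm loc}(\mathbb R)$ and solves
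$$(s^2-1)(\Phi''-\kappa^2\Phi)=2\Phi,\qquad\Phi',\ \kappa\Phi,\ \Phi/\langle s\rangle\in L^2(\mathbb R).$$
In particular $\Phi(\pm1)=0$. Multiply by $\bar\Phi/(s^2-1)$ and integrate over $|s|>1$. Every term has the same sign, so $\Phi=0$ there. Hence $\Phi(1)=\Phi'(1)=0$. For $0<s<1$ the equation gives $|\Phi''(s)|\lesssim\sup_{[s,1]}|\Phi'|$. Grönwall's inequality and uniqueness for the ODE then show that $\Phi\equiv0$, which proves the claim.

Now use (A.7) with a cutoff that vanishes for $|s|\le2$ and equals one from $|s|=3$ out to a fixed distance from $y_j$. The first integral is nonnegative and $\|\chi'G\|\to0$, so $\int\chi^2e\to0$.

For the region $|s|\le3$, use (A.6) with a cutoff supported in $|s|\le4$. The pairing $\langle\chi^2\Psi_n,W_n\rangle$ tends to zero by Lemma A.2(i) and the $L^2$ bound near $s=0$. This completes the contradiction and proves (2.2). Invertibility follows because $P$ is elliptic of index zero.

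*Step 3: proof of (2.3).* Split $P\psi$ into Fourier modes below and above $K\mu^{-1/4}$, measuring frequency by $(-\Delta)^{1/2}$. This gives $P\psi=g_1+\mu^{1/2}g_2$, with
$$\|g_1\|_1\le K\mu^{-1/4}\|P\psi\|,\qquad\|g_1\|\le\|P\psi\|,\qquad\|g_2\|_{-1}\le K^{-1}\mu^{-1/4}\|P\psi\|.$$
Taking $K=1$ proves the first bound.

For the second, consider a sequence with $\|P\psi\|=\mu^{1/4}$. The solution generated by $g_2$ has norm $O(1/K)$. For fixed $K$, the solution generated by $g_1$ tends to zero in $L^2$ by Step 1. Letting $K\to\infty$ gives $\|\psi\|\to0$.

Spectral stability was not used along sequences with $k_n\to\infty$. This proves the last assertion of the proposition. ∎

## Appendix B. Weighted bounds and regularity in the spectral parameter

Throughout this appendix $|c|\le C_0$, so that $\rho\lesssim r\lesssim1$. We write $q\in S^n$ if
$$|\partial_y^i\partial_c^jq|\lesssim r^{n-i-2j}.$$
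Only finitely many derivatives are used, and Lemmas B.1 and B.2 use only those in $y$. For example, $r,U'\in S^1$ and $U-c\in S^2$. Define
$$\|\phi\|_{\mathcal X}=\|\phi/r\|+\|\phi\|_1+\|(U-c)r^{-1}\Delta\phi\|+(\gamma^{1/2}+\mu^{1/4})\|\Delta\phi\|+\mu^{1/2}\|\Delta\phi\|_1,$$
$$\|g\|_{\mathcal Y}=\inf\big\{\|g_1/r\|+\|g_1\|_1+\|g_2\|_{-1}:\ g=g_1+\mu^{1/2}g_2\big\}.$$
Since $U''\ne0$ near the critical points, (2.2) and Lemma A.1 give
$$\|\phi\|_{\mathcal X}\lesssim\|P\phi\|_{\mathcal Y}.\tag{B.1}$$
The frequency splitting of Step 3 above, with $r\ge\mu^{1/4}$, also gives
$$\|g\|_{\mathcal Y}\lesssim\mu^{-1/4}\|g\|.\tag{B.2}$$

**Lemma B.1.** *Multiplication by a symbol in $S^0$ is bounded on $\mathcal X$ and on $\mathcal Y$. Let $E$ and $\tilde E$ have the form $e_1\partial_y+e_2$, with $e_i\in S^{-i}$. Then*
$$(U-c)E,\qquad\mu\Delta E,\qquad\mu E\Delta,\qquad\mu E\tilde E$$
*map $\mathcal X$ to $\mathcal Y$. Their norms are controlled by the seminorms of the coefficients, uniformly in $k$. On functions supported where $r\gtrsim K\mu^{1/4}$, the last three have norm $O(1/K)$.*

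*Proof.* Let $\|\phi\|_{\mathcal X}\le1$. The Leibniz rule gives
$$\|rE\phi\|+\mu^{1/2}\|E\phi\|_1+\mu^{3/4}\big(\|E\Delta\phi\|+\|E\tilde E\phi\|\big)\lesssim1.$$
Each of the last three bounds uses $r\ge\mu^{1/4}$ at least once, which accounts for the gain $1/K$. With (B.2), this treats the three viscous operators.

For $b=(U-c)/r\in S^1$, we have $\|\Delta(b\phi)\|\lesssim1$. Hence $\|b\phi'\|_1\lesssim1$, which treats $(U-c)E$.

Multiplication by $q\in S^0$ is bounded on $\mathcal X$ because $[\Delta,q]$ is an operator of the form $E$. On $\mathcal Y$, write $g_2=a'+kb$ with $a,b\in L^2$. The only extra term is $\mu^{1/2}q'a$, and it is covered by (B.2). ∎

**Lemma B.2.** *For $|\alpha|\le1$, uniformly in $k$,*
$$\|r^{-\alpha}\psi\|_{\mathcal X}\lesssim\|r^{-\alpha}P\psi\|_{\mathcal Y}.\tag{B.3}$$

*Proof.* Let $K$ be large, and write $s=y-y_j$ near $y_j$. For each $j$ with $4K^4\rho_j<1$, choose a smooth cutoff $0\le\vartheta_j\le1$ with $|\partial^i\vartheta_j(t)|\lesssim t^{-i}$. We take it supported in $(K^2\rho_j,K^{-2})$ and equal to one on $[2K^2\rho_j,K^{-2}/2]$. Near such $y_j$ put
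$$m=\exp\Big(\alpha\int_{|s|}^1\vartheta_j(t)\,\frac{dt}t\Big),$$
and put $m=1$ elsewhere. Then $|m'/m|\le1/|s|$. Both $mr^\alpha$ and its inverse belong to $S^0$, with constants depending on $K$. It therefore suffices to prove that, for one fixed $K$,
$$\|\phi\|_{\mathcal X}\lesssim\|P_m\phi\|_{\mathcal Y},\qquad P_m=mPm^{-1}.\tag{B.4}$$

First suppose that $\phi$ is supported in one region $K\rho_j\le|s|\le K^{-1}$. There $r\approx|s|$, $|U-c|\approx s^2$, and
$$\frac{U''}{U-c}=\frac2{s^2}\big(1+O(K^{-1})\big).$$
Write $m\Delta m^{-1}=\Delta+E$ and $w=\Delta\phi$. By Lemma B.1,
$$(U-c)(w+E\phi)-U''\phi+i\mu\Delta w=g,\qquad\|g\|_{\mathcal Y}\le\|P_m\phi\|_{\mathcal Y}+CK^{-1}\|\phi\|_{\mathcal X}.$$
Divide by $U-c$ and pair with $\phi$. We have
$$-\operatorname{Re}\langle m\Delta m^{-1}\phi,\phi\rangle=\|\phi\|_1^2-\|\phi\,m'/m\|^2\ge\|\phi\|_1^2-\|\phi/s\|^2,$$
while the potential contributes at least $\frac32\|\phi/s\|^2$. Put $\mathcal E=\|\phi\|_1+\|\phi/s\|$. Since $\mu^{1/2}\|\phi/(U-c)\|_1\lesssim K^{-2}\mathcal E$, we obtain
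$$\mathcal E\lesssim\|g\|_{\mathcal Y}+K^{-2}\|\phi\|_{\mathcal X}.$$
Next pair the undivided equation with $w$. Its real and imaginary parts give
$$\|sw\|^2+\gamma\|w\|^2+\mu\|w\|_1^2\lesssim\mathcal E\|sw\|+\|g\|_{\mathcal Y}\|\phi\|_{\mathcal X}.$$
With the second inequality of (A.2), this proves (B.4) for such $\phi$ when $K$ is large. The constant is independent of $K$.

For general $\phi$, choose cutoffs $\chi_j$ supported in these regions and equal to one on $K^2\rho_j\le|s|\le K^{-2}$. Taking them to vary logarithmically, we can arrange that $|\partial^i\chi_j|\lesssim r^{-i}/\log K$ for $i\ge1$. Put $\chi_0=1-\sum\chi_j$.

The weight $m$ is locally constant on the supports of $\chi_0$ and of each $\chi_j'$. Hence (B.1) applies to $\chi_0\phi$, and $[P_m,\chi_j]=[P,\chi_j]$. By Lemma B.1, these commutators have norm $O(1/\log K)$ from $\mathcal X$ to $\mathcal Y$. Summing gives
$$\|\phi\|_{\mathcal X}\lesssim\|P_m\phi\|_{\mathcal Y}+(\log K)^{-1}\|\phi\|_{\mathcal X},$$
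and (B.4) follows for $K$ large. ∎

*Proof of Proposition 2.2.* In this proof, constants may contain absolute powers of $\langle k\rangle$.

*Step 1: operators and vector fields.* Say that $Q$ has *order $n$* if it is a sum of operators
$$q,\qquad q(U-c)r^{-1}\partial_y,\qquad q(U-c)\partial_y^2,\qquad q\mu r^{i-4}\partial_y^i\quad(0\le i\le4),$$
with coefficients $q\in S^n$. The operator $P$ has order $0$, and conjugation by a power of $r$ preserves the order.

For $n=0$, each of these operators except the third maps $\mathcal X$ to $\mathcal Y$, by Lemma B.1 and (B.2). The third can be removed by subtracting $qP$. Conjugating and using (B.3), we find that every $Q$ of order $n$ satisfies
$$\|r^{-\alpha-n}Q\psi\|_{\mathcal Y}\lesssim\|r^{-\alpha}P\psi\|_{\mathcal Y},\qquad|\alpha|\le1.\tag{B.5}$$

Let $a=U'^3/r^4\in S^{-1}$, and define
$$D_1=(1-aU')\partial_y,\qquad D_2=\partial_c+a\partial_y.$$
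Then $X=D_1+U'D_2$. Since $1-aU'=(|U-c|^2+\mu)/r^4$, we have
$$D_j(U-c)\in(U-c)S^{-j}+\mu S^{-j-2}.$$
The coefficient of $\partial_y$ in $D_j$ lies in $S^{1-j}$, and $D_j$ maps $S^n$ to $S^{n-j}$. By the Leibniz rule, $[D_j,Q]$ therefore has order $n-j$ whenever $Q$ has order $n$.

*Step 2: removing the datum at the critical points.* Let $\chi$ be a fixed cutoff that equals one near the critical points and is supported where $U''\ne0$. Put $\phi_0=\chi g/U''$ and $\phi=\hat\psi+\phi_0$. Then
$$P\phi=\tilde g:=(1-\chi)g+(U-c)\Delta\phi_0+i\mu\Delta^2\phi_0.$$
The function $\tilde g$ satisfies the $S^2$ bounds with up to three derivatives. Symbols in $S^1$ are bounded in $\mathcal Y$, so $\|r^{-1}P\phi\|_{\mathcal Y}\lesssim1$.

The identity $PD_j\phi=D_j\tilde g-[D_j,P]\phi$ and (B.5) give $\|r^{j-1}PD_j\phi\|_{\mathcal Y}\lesssim1$. Next,
$$PD_2D_j\phi=D_2D_j\tilde g-[D_2,P]D_j\phi-[D_j,P]D_2\phi-[D_2,[D_j,P]]\phi.$$
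By (B.5), this is bounded in $r^{-1-j}\mathcal Y$. Since $(\rho/r)^j$ satisfies the $S^0$ bounds in $y$, it has norm $O(\rho^{-j})$ in $r^{-1}\mathcal Y$. Lemma B.2 now yields
$$\|r^{-1}\phi\|_{\mathcal X}+\|D_1\phi\|_{\mathcal X}+\|rD_2\phi\|_{\mathcal X}\lesssim1,\qquad\|rD_2D_j\phi\|_{\mathcal X}\lesssim\rho^{-j}.\tag{B.6}$$
Put $\Theta=X\phi=D_1\phi+U'D_2\phi$. It follows that
$$\|\Theta\|_{\mathcal X}\lesssim1,\qquad\|D_2\Theta\|_{\mathcal X}\lesssim\rho^{-2}.\tag{B.7}$$

*Step 3: returning to $\partial_c$.* If $\|u\|_{\mathcal X}\le1$, then
$$\|u/r\|+\|u'\|\lesssim1,\qquad\|u''\|\lesssim\min\{\gamma^{-1/2},\mu^{-1/4}\},\qquad\|u'''\|\lesssim\mu^{-1/2}.$$
Also $r^{-1}\lesssim\rho^{-1}\le\min\{\gamma^{-1/2},\mu^{-1/4}\}$. We substitute (B.6) and (B.7) into the identities
$$\partial_c=D_2-a\partial_y,\qquad\partial_c^2=D_2^2-2a\partial_yD_2+a^2\partial_y^2+(2aa'-D_2a)\partial_y,$$
where $2aa'-D_2a\in S^{-3}$. The Leibniz rule gives
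$$\|\partial_c\phi\|_{H^1}+\|\Theta\|_{H^2}\lesssim\gamma^{-1/2},$$
$$\|\partial_c^2\phi\|+\|\partial_c\Theta\|_{H^1}\lesssim\rho^{-2}+\rho^{-1}\gamma^{-1/2}\lesssim\rho^{-1}\gamma^{-1/2},$$
$$\|\partial_c^2\phi\|_{H^1}+\|\partial_c\Theta\|_{H^2}\lesssim\rho^{-2}\mu^{-1/4}+\rho^{-1}\mu^{-1/2}\lesssim\rho^{-1}\mu^{-1/2}.$$
Finally, $\phi_0$ is independent of $c$, and
$$X\hat\psi=\Theta-\phi_0',\qquad X\hat w=\Delta X\hat\psi-2U''\partial_c\hat\psi'-U'''\partial_c\hat\psi.$$
These formulas give (2.4). ∎
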